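\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\reals{{\mathbb R}}
\def\eps{\varepsilon}
\def\one{{\mathbf 1}}
\def\co{\operatorname{co}}
\def\sd{\bigtriangleup}
\def\scriptd{{\mathcal D}}
\def\scripte{{\mathcal E}}
\def\scriptf{{\mathcal F}}
\def\scriptp{{\mathcal P}}
\def\scriptq{{\mathcal Q}}
\newcommand{\set}[1]{\left\{#1\right\}}

\begin{document}

\title[Near equality, uniformly in the dimension]
{Near Equality In The Brunn-Minkowski Inequality For $A+A$, Uniformly In The Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $A\subset\reals^d$ satisfies $|A+A|\le(1+\delta)2^d|A|$, then $A$ differs from a convex set
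by a set of measure at most $C\delta|A|$, where $C$ is an absolute constant.
The corresponding statements for Gaussian measure and for the Pr\'ekopa-Leindler inequality
also hold with constants independent of the dimension.
\end{abstract}
\maketitle

\section{Introduction}

Sets whose sum is almost as small as the Brunn-Minkowski inequality allows are almost convex.
This principle has been made increasingly precise.
In dimension one it follows from Freiman's $3k-4$ theorem \cite{freiman}.
Christ \cite{christtwo},\cite{christ} proved it in every dimension, in qualitative form.
Figalli and Jerison \cite{FJ1},\cite{FJ2} obtained bounds by a power of the deficit,
and in \cite{FJ3} a linear bound for equal summands in dimensions at most three.
Van Hintum, Spink and Tiba \cite{HST} proved the linear bound for equal summands in every dimension $d$,
with a constant of size $d^{O(d)}$.
Figalli, van Hintum and Tiba found the optimal exponents for arbitrary pairs of sets \cite{FHT}
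and for the Pr\'ekopa-Leindler inequality \cite{FHTPL}; see also \cite{MR}.
All of these estimates deteriorate as the dimension increases.
The dependence on the dimension has been studied for sets which are assumed to be convex
\cite{FMP},\cite{EK},\cite{KM}, but for those the question of near convexity does not arise.
We show here that for equal summands, near convexity holds at the optimal rate
with no dependence on the dimension.

For a Borel set $A\subset\reals^d$ let
\[M(A)=\tfrac12(A+A)=\set{\tfrac12(a+a'): a,a'\in A}.\]
This set is analytic, hence measurable, and it contains $A$.
The deficit in the Brunn-Minkowski inequality for the pair $(A,A)$ is
$2^{-d}|A+A|-|A|=|M(A)\setminus A|$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property.
For every $d\ge1$ and every Borel set $A\subset\reals^d$ of finite measure,
there is a convex set $K\subset\reals^d$ such that
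\begin{equation}\label{eq:main}
|A\sd K|\le C\big(2^{-d}|A+A|-|A|\big).
\end{equation}
\end{theorem}

The empty set counts as convex, and no smallness of the deficit is assumed.
The linear rate is optimal, as one sees by removing a small ball from the center of a larger one.

The theorems on sumsets cited above enclose $A$ in a convex set.
That cannot be done uniformly in $d$. If a distant point is adjoined to a convex body of volume $1$,
then the deficit is $2^{-d}$, while the convex hull is arbitrarily large.
Those theorems are therefore necessarily confined to relative deficits below $2^{-d}$.
Theorem~\ref{thm:main} gives information whenever the relative deficit $\delta$ is below an absolute constant.
It shows that stray points are the only obstruction: after a fraction $C\delta$ of $A$ is discarded,
the convex hull of the remainder has measure at most $(1+C\delta)|A|$.

The same proof applies to Gaussian measure, and uniformity then gives a result in infinite dimensions.

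\begin{theorem}\label{thm:gauss}
Let $\gamma$ be the standard Gaussian measure on $\reals^d$ or on $\reals^{\mathbb N}$.
For every Borel set $A$ there is a convex Borel set $K$ such that
\[\gamma(A\sd K)\le C\,\gamma(M(A)\setminus A),\]
where $C$ is an absolute constant.
\end{theorem}

Uniformity also allows a direct passage from sets to functions.
The next statement was proved in \cite{FHTPL} with a constant depending on $d$.

\begin{corollary}\label{cor:PL}
Let $f,h:\reals^d\to[0,\infty)$ be integrable Borel functions such that
$h(\frac{x+y}2)\ge\sqrt{f(x)f(y)}$ for all $x,y$. Then, with $C$ as in \eqref{eq:main},
\[\inf_{g\ \text{\rm log-concave}}\|f-g\|_1\le C\int(h-f).\]
\end{corollary}

\begin{corollary}\label{cor:pairs}
Let $A,B\subset\reals^d$ be Borel sets with $|A|=|B|=1$ and $|\frac12(A+B)|=1+\delta$.
Then, with $C$ as in \eqref{eq:main},
\begin{align}
\inf_{K\ \text{\rm convex}}\big(|A\sd K|+|B\sd K|\big)&\le 2C\delta+(C+1)|A\sd B|,\label{eq:pair1}\\
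\inf_{g\ \text{\rm log-concave}}\|\one_A*\one_B-g\|_1&\le C(2\delta+\delta^2).\label{eq:pair2}
\end{align}
\end{corollary}

The term $|A\sd B|$ in \eqref{eq:pair1} cannot be bounded by a quantity which tends to zero with $\delta$
uniformly in $d$, even after translation.
Let $d$ be even, let $A$ be the unit cube, and let $B$ be a box with $d/2$ sides of length $e^{s}$ and
$d/2$ of length $e^{-s}$, where $s=d^{-3/4}$. Then $1+\delta=\cosh(s/2)^d\to1$,
while $\sup_v|A\cap(B+v)|=e^{-sd/2}\to0$.
One may still ask whether each of two distinct summands must separately be nearly convex, uniformly in $d$.
That question is not settled here, because our proof uses the symmetry which interchanges two equal summands.
The constant $C$ is not made explicit, because one step is a compactness argument in dimensions at most three.

The principal new ingredient is a construction of random triples $z-\xi$, $z$, $z+\xi$.
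In high dimensions, the midpoint of two independent points of a convex body typically lies in a region of
exponentially small relative volume, about which a small deficit says nothing.
We need triples for which the distributions of the endpoints are bounded above, and that of the midpoint below,
by absolute multiples of the underlying measure. The triples must also be long enough to span the holes in $A$,
whatever their shapes and scales may be.
We obtain them from a density
\begin{equation}\label{eq:form}
\exp\big(W(z)-U(z+\xi)-U(z-\xi)\big)
\end{equation}
by nearly minimizing a functional over pairs of \emph{convex} functions $U,W$.
The resulting measure has three properties:
(i) its marginals satisfy the required bounds;
(ii) the two endpoints rarely fall into holes together;
(iii) it is log-concave, and even in $\xi$, over each cell of a convex partition in the variable $z$.
Property (iii) permits localization to dimension three, where Christ's theorem applies.
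This controls the part of a well chosen convex set which $A$ fails to fill.
A separate argument controls the part of $A$ which lies outside that set.

Several earlier ideas are used. The functional is modeled on the dual problem of entropic optimal transport.
Restricting the potentials to be convex corresponds to constraints in the convex order, as in \cite{GRST}.
That the inequalities of Pr\'ekopa and H\"older propagate convexity between such potentials
was exploited by Fathi, Gozlan and Prod'homme \cite{FGP}.
The localization method is that of Lov\'asz and Simonovits \cite{LS},
in the form given by Fradelizi and Gu\'edon \cite{FG}.
Summation of deficits over convex partitions is a basic device in \cite{FHT}.

\begin{notation}
Fix $\kappa\ge0$, and let $d\mu(x)=e^{-\kappa|x|^2}dx$ on $\reals^d$.
The two theorems correspond to $\kappa=0$ and $\kappa=\frac12$. Set
\[\Delta(A)=\mu(M(A)\setminus A).\]
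If $Q$ is convex then $M(A\cap Q)\subset M(A)\cap Q$, so
\begin{equation}\label{eq:restrict}
\Delta(A\cap Q)\le\mu\big((M(A)\setminus A)\cap Q\big).
\end{equation}
A convex body is a compact convex set with nonempty interior, and $\co(X)$ is the convex hull of $X$.
We write $t_+=\max(t,0)$ and $\log_+t=(\log t)_+$.
For $(z,\xi)\in\reals^d\times\reals^d$ we always write
\[y=z+\xi,\qquad y'=z-\xi.\]
An expression such as $\pi(y\in X)$ denotes the $\pi$-measure of $\set{(z,\xi):y\in X}$.
The constants $L,C_1,C_2$ below are absolute.
\end{notation}

\section{Preliminaries on log-concave measures}

A measure is called log-concave if it has a log-concave density with respect to Lebesgue measure
on the affine hull of its support. Point masses are included.
We use three classical facts \cite{prekopa},\cite{borell}.
Marginals of log-concave functions are log-concave.
The log-concave probability measures on a compact convex set form a weakly compact family.
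A log-concave measure, in particular $\mu$, satisfies
\begin{equation}\label{eq:BM}
\mu\big(\tfrac12(X+Y)\big)^2\ge\mu(X)\mu(Y)
\end{equation}
for all Borel sets $X,Y$.

The only stability result needed is the following case of \cite[Theorem 1.1]{christ}.
It will be used only for $m\le3$.

\begin{theorem}[Christ]\label{thm:christ}
Fix $m\ge1$. If $D_n\subset\reals^m$ are compact sets of positive measure and $|M(D_n)|/|D_n|\to1$,
then $|\co(D_n)|/|D_n|\to1$.
\end{theorem}

The next lemma is a form of the localization theorem of \cite{FG}. We include the short proof.

\begin{lemma}\label{lemma:localize}
Let $P\subset\reals^m$ be compact and convex, and let $F_0,\dots,F_k$ be bounded upper semicontinuous functions on $P$.
Let $\lambda$ be a log-concave probability measure on $P$ with $\int F_j\,d\lambda\ge0$ for $1\le j\le k$.
Then there is a log-concave probability measure $\nu$ on $P$ such that
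\[\int F_0\,d\nu\ge\int F_0\,d\lambda,\qquad \int F_j\,d\nu\ge0\quad(1\le j\le k),\]
and the dimension of the support of $\nu$ is at most the number of $j\ge1$ for which $\int F_j\,d\nu=0$.
\end{lemma}

\begin{proof}
The log-concave probability measures on $P$ which satisfy the $k$ constraints form a nonempty compact set $\scriptp$.
Those which maximize the integral of $F_0$ form a nonempty compact subset.
Among these choose $\nu$ with least variance $\int|x|^2d\nu-|\int x\,d\nu|^2$.
Let $H$ be the affine hull of its support, and let $I=\set{j\ge1:\int F_j\,d\nu=0}$.

If $\dim H>\#I$, there is a nonzero affine function $\ell$ on $H$ with $\int\ell\,d\nu=0$
and $\int\ell F_j\,d\nu=0$ for all $j\in I$.
For small $t>0$ both measures $(1\pm t\ell)\nu$ belong to $\scriptp$.
Their average is $\nu$, so both are maximizers.
They assign different means to $\ell$, so they have different barycenters.
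Hence one of them has smaller variance than $\nu$, a contradiction.
\end{proof}

\section{On coverings by two nearly convex sets}

Suppose that two closed convex sets cover a convex body.
If each of them meets a given half-space within that body, then so does their intersection.
This is the simplest case of a theorem of Klee \cite{klee}.
We need a version which tolerates errors of small measure, uniformly in the dimension.

\begin{lemma}\label{lemma:cover}
For each $c\in(0,1)$ there is $\zeta(c)>0$ with the following property, for every $m$.
Let $\lambda$ be a log-concave probability measure on a compact convex set $P\subset\reals^m$.
Let $D,D'\subset P$ and $T\subset(-\infty,0]$ be compact, and let $s$ be an affine function with
$s(D\cap D')\cap T=\emptyset$. Suppose that each of the sets
\[X_1=D\cap s^{-1}(T),\quad X_2=D'\cap s^{-1}(T),\quad X_3=D\cap D'\cap\set{s\ge0}\]
has $\lambda$-measure at least $c$. Then $\lambda(B)\ge\zeta(c)$, where
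\[B=(M(D)\setminus D)\cup(M(D')\setminus D')\cup\big(P\setminus(D\cup D')\big).\]
\end{lemma}

\begin{proof}
We first make two reductions. Both use the fact that intersecting $P,D,D'$ with a closed convex set
does not enlarge $B$.

Let $O\supset B$ be open, with $\lambda(O)$ as close to $\lambda(B)$ as desired.
Apply Lemma~\ref{lemma:localize} with $F_0=-\one_O$ and $F_j=\one_{X_j}-c$,
and restrict to the affine hull of the support of the resulting measure.
Since $X_1,X_3$ are nonempty and $s(X_1)\cap s(X_3)=\emptyset$, the function $s$ is not constant there.
So it suffices to treat the case in which $1\le m\le3$, $s$ is nonconstant,
and $\lambda$ has an upper semicontinuous log-concave density $\rho$.

Let $\rho_0=\max\rho$ and $Q_t=\set{\rho\ge e^{-t}\rho_0}$.
Then $\rho_0|Q_1|\le e$, and log-concavity gives $|Q_t|\le t^m|Q_1|$ for $t\ge1$. Hence
\[\lambda(P\setminus Q_R)\le e\sum_{j\ge R}e^{-j}(j+1)^3\le c/2\]
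for an integer $R$ depending only on $c$.
For $X\subset Q_R$ we have $e^{-R}\lambda(X)\le|X|/|Q_R|\le2e^R\lambda(X)$.
After replacing $P$ by $Q_R$ and decreasing $c$, we may therefore assume that $\lambda$ is normalized
Lebesgue measure on $P$. By John's theorem we may assume that $P$ lies between the balls of radii $1$ and $3$ about $0$.
By rescaling $s$ and $T$ we may assume that $|\nabla s|=1$.

If the lemma were false, there would be a sequence of such configurations $(P_n,D_n,D_n',s_n,T_n)$,
in one fixed $\reals^m$, with $|B_n|\to0$. Each $s_n$ vanishes somewhere in $P_n$.
Pass to a subsequence along which $s_n\to s$, and along which $P_n$, $\co(D_n)$, $\co(D_n')$
converge in the Hausdorff metric to convex bodies $P,\scriptd,\scriptd'$.
By Theorem~\ref{thm:christ},
\[|D_n\sd\scriptd|+|D_n'\sd\scriptd'|\to0.\]
The closed set $\scriptd\cup\scriptd'$ has full measure in $P$, so it equals $P$.
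Moreover $\scriptd\cap\scriptd'\cap\set{s\ge0}$ has positive measure.
Let $\alpha$ be the minimum of $s$ on the convex body $\scriptd\cap\scriptd'$.

We claim that $|T_n\cap[\alpha+\theta,\infty)|\to0$ for each $\theta>0$.
Choose two balls of the same radius $r$ inside $\scriptd\cap\scriptd'$,
whose centers $x,x'$ satisfy $s(x)<\alpha+\theta$ and $s(x')>0$.
For large $n$ and $\alpha+\theta\le t\le0$, the hyperplane $\set{s_n=t}$ meets the segment $[x,x']$.
Its intersection with $\scriptd\cap\scriptd'$ therefore contains an $(m-1)$-dimensional ball of radius $r$.
If $t\in T_n$, this hyperplane misses $D_n\cap D_n'$.
Since $|(\scriptd\cap\scriptd')\setminus(D_n\cap D_n')|\to0$, the claim follows by Fubini's theorem.

Thus $|P_n\cap s_n^{-1}(T_n\cap[\alpha-\theta,\infty))|\le O(\theta)+o(1)$.
Fix a small $\theta$. The hypotheses on $X_1,X_2$ now show that
$D_n\cap\set{s_n<\alpha-\theta}$ and $D_n'\cap\set{s_n<\alpha-\theta}$
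have measures bounded away from zero for large $n$.
So both $\scriptd$ and $\scriptd'$ meet $P\cap\set{s<\alpha}$.
This set is connected and is covered by the two closed sets $\scriptd,\scriptd'$,
so it meets $\scriptd\cap\scriptd'$. That contradicts the definition of $\alpha$.
\end{proof}

\section{Properties of symmetric log-concave measures}

Let $\Omega\subset\reals^d$ be a convex body and let $A\subset\Omega$ be compact.
For a convex body $Q\subset\Omega$ let
\[P(Q)=\set{(z,\xi):z\in Q,\ y\in\Omega,\ y'\in\Omega}.\]
For a measure $\pi$ on $P(\Omega)$ define
\[\scripte(\pi)=\pi\big(y\in M(A)\setminus A\big)+\pi\big(y\notin A,\ y'\notin A\big).\]
If $z\notin M(A)$ then $y\notin A$ or $y'\notin A$.
So if $\pi$ is even in $\xi$, then $\pi(z\notin M(A))\le2\pi(y\notin A)$.
Log-concavity allows the factor $2$ to be replaced by an arbitrarily small one.

\begin{proposition}\label{prop:symmetric}
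For each $\eps\in(0,1)$ there is $C_\eps<\infty$, depending only on $\eps$, with the following property.
Let $d\pi=p\,dz\,d\xi$ on $P(Q)$, where $p>0$ is continuous, log-concave, and even in $\xi$.
If $\pi(y\notin A)\le\frac14\pi(P(Q))$, then
\begin{equation}\label{eq:symmetric}
\pi(z\notin M(A))\le\eps\,\pi(y\notin A)+C_\eps\,\scripte(\pi).
\end{equation}
\end{proposition}

\begin{proof}
Let $C_\eps=\max\big(16/\eps,\ 2/\zeta(\eps/32)\big)$.
If \eqref{eq:symmetric} fails, there is a compact set $N\subset Q\setminus M(A)$ with
$\pi(z\in N)>\eps\pi(y\notin A)+C_\eps\scripte(\pi)$.

For $z\in Q$ let $\pi_z$ be the measure $p(z,\xi)\,d\xi$ on the fiber of $P(Q)$ over $z$. Set
\[q_0(z)=\pi_z(P(Q)),\qquad q_1(z)=\pi_z(y\notin A),\qquad q_2(z)=\scripte(\pi_z).\]
These functions are continuous, by continuity of $p$ and of translation in $L^1$.
By symmetry, $q_1\ge q_0/2$ on $N$.
Apply Lemma~\ref{lemma:localize} to normalized Lebesgue measure on $Q$, with
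\[F_0=\one_Nq_0-\eps q_1-C_\eps q_2,\qquad F_1=\tfrac14q_0-q_1.\]
The resulting measure $\nu$ has $\int F_0\,d\nu>0$.
It is not a point mass, because $F_0(z)>0$ implies $F_1(z)<0$.
So its support spans a line $\Lambda$, and $\int F_1\,d\nu=0$.

Let $\lambda$ be the probability measure proportional to $\int\pi_z\,d\nu(z)$.
It is a log-concave measure on $P=P(Q)\cap(\Lambda\times\reals^d)$, it is even in $\xi$, and
\[\lambda(y\notin A)=\tfrac14,\qquad \lambda(z\in N)>\tfrac\eps4+C_\eps\scripte(\lambda).\]
In particular $\scripte(\lambda)<1/C_\eps$.
Let $D=P\cap\set{y\in A}$ and $D'=P\cap\set{y'\in A}$. Then $\lambda(D\cap D')\ge\frac12$.

Let $s$ be an affine coordinate on $\Lambda$, regarded as a function of $(z,\xi)$.
Choose medians of $s$ for the restrictions of $\lambda$ to $\set{z\in N}$ and to $D\cap D'$.
After translating $s$, and reversing its sign if necessary,
the first median is $0$ and the second is nonnegative.
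Let $T=s(N\cap\Lambda)\cap(-\infty,0]$. Then
\[\lambda(s\in T)\ge\eps/8,\qquad \lambda(D\cap D'\cap\set{s\ge0})\ge1/4.\]
By symmetry,
\[\lambda(D\cap s^{-1}(T))=\lambda(D'\cap s^{-1}(T))\ge\tfrac12\big(\eps/8-\scripte(\lambda)\big)\ge\eps/32.\]
On $D\cap D'$ we have $z\in M(A)$, so $s(D\cap D')\cap T=\emptyset$.
Thus Lemma~\ref{lemma:cover} applies with $c=\eps/32$.
But $M(D)\setminus D\subset\set{y\in M(A)\setminus A}$, and likewise for $D'$ and $y'$.
So the set $B$ of that lemma satisfies $\lambda(B)\le2\scripte(\lambda)<\zeta(\eps/32)$, a contradiction.
\end{proof}

\section{On the construction of a coupling}

Let $K$ be a convex body, let $E\subset K$ be a Borel set with $\mu(E)>0$, and let $L\ge1$.
The hypothesis of this section is that
\begin{equation}\label{eq:sparse}
L\int_E\phi\,d\mu\le\int_K\phi\,d\mu
\quad\text{for all continuous convex }\phi:K\to[0,\infty).
\end{equation}
In the application, $E$ will be the set of holes $K\setminus A$.

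\begin{proposition}\label{prop:coupling}
Assume \eqref{eq:sparse}, and let $\tau>0$.
There exist a convex body $\Omega\supset K$ with $\mu(\Omega\setminus K)\le\tau$,
finitely many convex bodies $Q_i$ which partition $\Omega$ up to null sets,
and a measure $\pi$ on $P(\Omega)$, with the following properties.
The density of $\pi$ is positive, continuous, even in $\xi$, and log-concave on each $P(Q_i)$. Moreover,
\begin{align}
\pi(z\in X)&\ge\tfrac L2\,\mu(E\cap X)-\tau&&\text{if $X$ is a union of cells $Q_i$},\label{eq:c1}\\
\pi(z\in X)&\ge\tfrac14\,\mu(X)-2\tau&&\text{for Borel $X\subset K$},\label{eq:c2}\\
\pi(y\in X)&\le12\,\mu(X)+2\tau&&\text{for Borel $X\subset\Omega$},\label{eq:c3}
\end{align}
and
\begin{equation}\label{eq:c4}
\pi(y\in E,\ y'\in E)\le70L^{-1/2}\mu(E)+O(\tau),
\end{equation}
where the implicit constant depends only on $L$.
\end{proposition}

\begin{proof}
Let $B_r$ be the closed ball of radius $r$ about $0$, and let $\Omega=K+B_r$.
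Choose $r>0$ so small that $\mu(\Omega\setminus K)\le\tau$, and that
$e^{-\kappa|z|^2}\le2e^{-\kappa|z+\xi|^2}$ for $(z,\xi)\in K\times B_r$.
For continuous convex functions $U,W:\Omega\to[0,\infty)$ define
\[d\pi_{U,W}=e^{W(z)-U(y)-U(y')}\,d\mu(z)\,d\xi\quad\text{on }P(\Omega)\]
and
\[\scriptf(U,W)=\pi_{U,W}(P(\Omega))+2\int_\Omega(3-L\one_E)\,U\,d\mu-\frac12\int_K(1+L\one_E)\,W\,d\mu.\]
This functional is continuous with respect to uniform convergence.

\medskip\noindent\emph{Step 1: $\scriptf$ is bounded below.}
Let $b=|B_r|^{-1}$. Restrict the first term to $K\times B_r$, and use $e^u\ge bu+b-b\log b$.
By the choice of $r$,
\[b\int_K\int_{B_r}U(z\pm\xi)\,d\xi\,d\mu(z)\le2\int_\Omega U\,d\mu.\]
Hence, for a real number $c_0$ independent of $U,W$,
\[\pi_{U,W}(P(\Omega))\ge c_0+\int_KW\,d\mu-4\int_\Omega U\,d\mu.\]
By \eqref{eq:sparse}, it follows that
\[\scriptf(U,W)\ge c_0+2\int_\Omega(1-L\one_E)U\,d\mu+\frac12\int_K(1-L\one_E)W\,d\mu\ge c_0.\]
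The value of $c_0$ will play no role.

\medskip\noindent\emph{Step 2: choice of $\pi$, and proof of \eqref{eq:c1}.}
Choose $(U,W_0)$ with $\scriptf(U,W_0)<\inf\scriptf+\tau$.
By uniform approximation we may take $W_0=\max_{1\le i\le n}\ell_i$,
where the $\ell_i$ are affine functions with distinct gradients.
For $v\in[0,\infty)^n$ let $W_v=\max_i(\ell_i+v_i)$.
By Step 1, the function $v\mapsto\scriptf(U,W_v)+\tau\max_iv_i$ attains its minimum.
Fix a minimizer $v$, and set $W=W_v$ and $\pi=\pi_{U,W}$. Then $\scriptf(U,W)\le\scriptf(U,W_0)$, so
\begin{equation}\label{eq:nearmin}
\scriptf(\tilde U,\tilde W)-\scriptf(U,W)\ge-\tau\quad\text{for all admissible }\tilde U,\tilde W.
\end{equation}

The cells $Q_i$ are those sets $\set{z\in\Omega:W(z)=\ell_i(z)+v_i}$ which have nonempty interior.
Since $W$ is affine on $Q_i$, the density of $\pi$ is log-concave on $P(Q_i)$.
Let $X=\bigcup_{i\in I}Q_i$, and increase $v_i$ by $t>0$ for every $i\in I$.
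The increment of $W$, divided by $t$, lies in $[0,1]$ and tends to $\one_X$ as $t\to0$.
The term $\tau\max_iv_i$ increases by at most $\tau t$. Minimality of $v$ gives
\[\pi(z\in X)-\frac12\int_{K\cap X}(1+L\one_E)\,d\mu+\tau\ge0,\]
which implies \eqref{eq:c1}.

\medskip\noindent\emph{Step 3: proof of \eqref{eq:c2}.}
The $z$-marginal of $\pi$ is $g\,d\mu$, where
\[g(z)=e^{W(z)}\int_{\set{\xi:\,z\pm\xi\in\Omega}}e^{-U(z+\xi)-U(z-\xi)}\,d\xi.\]
The integral is a log-concave function of $z$, by Pr\'ekopa's theorem.
So $W-\log(4g)$ is finite and convex in the interior of $\Omega$,
and is there the supremum of a sequence of affine functions $a_j$.
The functions $\max(W,a_1,\dots,a_k)$ are admissible, and increase almost everywhere to $W+\psi$,
where $\psi=\log_+(1/(4g))$.
Use them in \eqref{eq:nearmin} with $\tilde U=U$, discard the nonpositive term involving $\one_E$,
and let $k\to\infty$. This gives
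\[-\tau\le\int_\Omega(e^\psi-1)g\,d\mu-\frac12\int_K\psi\,d\mu.\]
Now $(e^\psi-1)g=(\frac14-g)_+$, while $\psi\ge4(\frac14-g)_+$. Therefore
\[\int_K(\tfrac14-g)_+\,d\mu\le\tau+\tfrac14\mu(\Omega\setminus K)\le2\tau,\]
which implies \eqref{eq:c2}.

\medskip\noindent\emph{Step 4: proof of \eqref{eq:c3}.}
Let $Y\subset\Omega$ have positive measure.
The $y$-marginal of the restriction of $\pi$ to $\set{y'\in Y}$ is $f_Y\,d\mu$, where
\[f_Y(y)=2^{-d}e^{-U(y)}\int_Y
\exp\Big(W\big(\tfrac{y+y'}2\big)+\kappa|y|^2-\kappa\big|\tfrac{y+y'}2\big|^2-U(y')\Big)\,dy'.\]
The exponent is a convex function of $y$ for each $y'$.
By H\"older's inequality the continuous function $U+\log f_Y$ is convex. So for every $c>0$,
\[\tilde U=U+\log_+(f_Y/c)=\max\big(U,\ U+\log(f_Y/c)\big)\]
is admissible.

Take $Y=\Omega$, $c=12$ and $\tilde W=W$.
The factor $e^{-U(y')}$ can only decrease, and the change in the factor $e^{-U(y)}$
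reduces the total mass of $\pi$ by $\int(f_\Omega-12)_+\,d\mu$.
Since $\log_+t\le(t-1)_+$, \eqref{eq:nearmin} gives
\[-\tau\le-\int(f_\Omega-12)_+\,d\mu+6\int\log_+(f_\Omega/12)\,d\mu\le-\frac12\int(f_\Omega-12)_+\,d\mu.\]
This implies \eqref{eq:c3}.

\medskip\noindent\emph{Step 5: proof of \eqref{eq:c4}.}
Now take $Y=E$, $c=12L^{-1/2}$ and $\tilde W=W$, and let $\psi=\log_+(f_E/c)$.
The total mass does not increase when $U$ is replaced by $U+\psi$. So \eqref{eq:nearmin} gives
\[2L\int_E\psi\,d\mu\le6\int_\Omega\psi\,d\mu+\tau\le\frac6c\,\pi(y'\in E)+\tau\le\frac{72}c\,\mu(E)+O(\tau),\]
by \eqref{eq:c3} and symmetry.
Hence $E_1=E\cap\set{\psi>1}$ satisfies $\mu(E_1)\le36(cL)^{-1}\mu(E)+O(\tau)$.
On $E\setminus E_1$ we have $f_E\le ec$. Using \eqref{eq:c3} again,
\[\pi(y\in E,\ y'\in E)\le ec\,\mu(E)+\pi(y\in E_1)\le\Big(ec+\frac{432}{cL}\Big)\mu(E)+O(\tau).\]
The coefficient is $(12e+36)L^{-1/2}\le70L^{-1/2}$.
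\end{proof}

\section{Interior structure}

We can now show that if the holes in a set satisfy \eqref{eq:sparse},
then a fixed proportion of them are filled by midpoints.

\begin{proposition}\label{prop:interior}
There are absolute constants $L,C_1\ge1$ with the following property.
Let $A$ be a compact subset of a convex body $K\subset\reals^d$.
If $E=K\setminus A$ satisfies \eqref{eq:sparse}, then $\mu(E)\le C_1\Delta(A)$.
\end{proposition}

\begin{proof}
Let $\eps=1/192$, let $C_\eps$ be as in Proposition~\ref{prop:symmetric}, and fix $L$ so large that
\begin{equation}\label{eq:L}
24L^{-1}+70C_\eps L^{-1/2}\le\tfrac1{16}.
\end{equation}
Write $\beta=\mu(E)$ and $\Delta=\Delta(A)$. We may assume that $\beta>0$.
Take $\Omega,Q_i,\pi$ from Proposition~\ref{prop:coupling}.
Since $\Omega\setminus A=E\cup(\Omega\setminus K)$, \eqref{eq:c3} and \eqref{eq:c4} give
\begin{equation}\label{eq:twobounds}
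\pi(y\notin A)\le12\beta+O(\tau),\qquad\scripte(\pi)\le12\Delta+70L^{-1/2}\beta+O(\tau).
\end{equation}

Let $Z$ be the union of those cells $Q_i$ for which
\[\pi(z\in Q_i,\ y\notin A)>\tfrac14\pi(z\in Q_i).\]
Then $\pi(z\in Z)\le48\beta+O(\tau)$. By \eqref{eq:c1}, $\mu(E\cap Z)\le96L^{-1}\beta+O(\tau)$.
So the set $X=E\setminus(M(A)\cup Z)$ satisfies
\[\mu(X)\ge\beta-\Delta-96L^{-1}\beta-O(\tau).\]
Proposition~\ref{prop:symmetric} applies to the restriction of $\pi$ to $P(Q_i)$ for each of the other cells.
Summing over them,
\[\pi(z\in X)\le\eps\,\pi(y\notin A)+C_\eps\scripte(\pi).\]
Combine this with \eqref{eq:c2} and \eqref{eq:twobounds}, and let $\tau\to0$, to obtain
\[\tfrac14\big(\beta-\Delta-96L^{-1}\beta\big)\le\tfrac1{16}\beta+C_\eps\big(12\Delta+70L^{-1/2}\beta\big).\]
By \eqref{eq:L}, $\beta\le(2+96C_\eps)\Delta$.
\end{proof}

The constant $L$ is fixed from now on.

\section{Exterior structure}

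Suppose that a convex set is nearly contained in $A$, but misses a significant part of $A$.
We show that it can be enlarged by a layer which consists almost entirely of points of $A$.
The thickness of the layer is chosen separately for each facet.

\begin{lemma}\label{lemma:exterior}
Let $A\subset\reals^d$ be compact, and let $K$ be a convex polytope with nonempty interior.
Set $\eta=\mu(A\setminus K)$ and $\beta=\mu(K\setminus A)$, and suppose that $\eta\le4\mu(K)$.
For any $\eps\in(0,\frac18]$ and $\tau>0$ there is a convex polytope $K_1\supset K$ such that
\begin{align}
\mu(K_1\setminus K)&\le\eps(1+8\eps)\eta+\tau,\label{eq:e1}\\
\mu\big(A\cap(K_1\setminus K)\big)&\ge\eps(1-\eps)\eta-3\Delta(A)-\beta.\label{eq:e2}
\end{align}
\end{lemma}

\begin{proof}
Write $K=\bigcap_{i=1}^n\set{\ell_i\le0}$, with one affine function $\ell_i$ for each facet.
For $w\in(0,\infty)^n$ define
\[\phi=\max_iw_i\ell_i,\qquad R_i=\set{x\in\reals^d:\phi(x)=w_i\ell_i(x)}.\]
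The sets $R_i$ are convex, and partition $\reals^d$ up to null sets. The quantities
\[G_i(w)=\mu\big(R_i\cap\set{-1<\phi\le0}\big)-\eps\,\mu\big(R_i\cap(A\setminus K)\big)\]
are continuous in $w$.

Let $0<\sigma<\mu(K)/(2n)$. We claim that there is $w$ with
\begin{equation}\label{eq:balance}
0\le G_i(w)\le\sigma\quad\text{for all }i.
\end{equation}
Choose $0<a<b$ so that for all $i$, $a\ell_i>-1$ on $K$ and $\mu(K\cap\set{b\ell_i>-1})\le\sigma$.
Compose $w\mapsto w+G(w)$ with the nearest point projection onto $[a,b]^n$.
By Brouwer's theorem this map has a fixed point $w\in[a,b]^n$.
There $G_i=0$ if $a<w_i<b$, $G_i\le0$ if $w_i=a$, and $G_i\ge0$ if $w_i=b$.
In the last case $G_i\le\sigma$, by the choice of $b$.
If some $w_i$ were equal to $a$, then $\phi>-1$ on all of $K$, and
\[n\sigma\ge\sum_jG_j=\mu(K)-\eps\eta\ge\mu(K)/2,\]
which is false. This proves \eqref{eq:balance}.

Fix this $w$, and let $K_t=\set{\phi\le t}$, so that $K_0=K$.
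By \eqref{eq:balance}, $u=\mu(K\setminus K_{-1})\le\eps\eta+n\sigma<\mu(K)$.
Since $\frac12(K_{-1}+K_1)\subset K$, \eqref{eq:BM} gives $\mu(K_1)\le\mu(K)^2/(\mu(K)-u)$. That is,
\[\mu(K_1\setminus K)\le\frac{u}{1-u/\mu(K)}.\]
Since $\eta\le4\mu(K)$ and $(1-4\eps)^{-1}\le1+8\eps$, this gives \eqref{eq:e1} when $\sigma$ is small enough.

Now fix $i$. For $t\in\set{-1,0,1}$ let $A_t=A\cap R_i\cap\set{\phi>t}$ and $a_t=\mu(A_t)$.
Let $\delta_i=\mu(R_i\cap(M(A)\setminus A))$ and $\beta_i=\mu(R_i\cap(K\setminus A))$.
Because $\phi$ is affine on the convex set $R_i$,
\[\tfrac12(A_{-1}+A_1)\subset M(A)\cap R_i\cap\set{\phi>0}.\]
So $a_{-1}a_1\le(a_0+\delta_i)^2$ by \eqref{eq:BM}.
By \eqref{eq:balance}, $a_{-1}\ge(1+\eps)a_0-\beta_i$. Since $a_1\le a_0$,
\[(1+\eps)a_0a_1\le(a_0+\delta_i)^2+\beta_ia_0.\]
If $\delta_i<a_0$, it follows that $(1+\eps)a_1\le a_0+3\delta_i+\beta_i$.
If $\delta_i\ge a_0$, that inequality holds trivially. In both cases,
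\[a_0-a_1\ge\eps(1-\eps)a_0-3\delta_i-\beta_i.\]
Summing over $i$ gives \eqref{eq:e2}.
\end{proof}

\section{Conclusion of proof}

For a compact set $A$ and a compact convex set $K$, possibly empty, let
\[J(A,K)=\mu(A\cap K)-L\mu(K\setminus A),\qquad\Gamma(A)=\sup_KJ(A,K).\]
It suffices to consider $K\subset\co(A)$, so the supremum is attained, by Blaschke's selection theorem.
$\Gamma$ is nondecreasing with respect to inclusion, and a maximizer $K$ satisfies
\begin{equation}\label{eq:gap}
\mu(A\sd K)\le\mu(A\setminus K)+L\mu(K\setminus A)=\mu(A)-\Gamma(A).
\end{equation}
The two preceding sections improve a crude convex approximation to a sharp one.

\begin{lemma}\label{lemma:improve}
There is an absolute constant $C_2$ such that for every compact $A\subset\reals^d$ with $\mu(A)>0$,
\[\Gamma(A)\ge\tfrac14\mu(A)\quad\Longrightarrow\quad\Gamma(A)\ge\mu(A)-C_2\Delta(A).\]
\end{lemma}

\begin{proof}
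Let $K$ be a maximizer. Set $E=K\setminus A$, $\beta=\mu(E)$, and $\eta=\mu(A\setminus K)$.
Since $\mu(A\cap K)\ge\frac14\mu(A)$, $K$ is a convex body and $\eta\le3\mu(K)$.

Let $\phi\ge0$ be continuous and convex on $K$, and let $t\ge0$.
Comparing $K$ with the convex set $K\cap\set{\phi\le t}$ gives
\[L\mu(E\cap\set{\phi>t})\le\mu(K\cap\set{\phi>t}).\]
Integration in $t$ yields \eqref{eq:sparse}.
By Proposition~\ref{prop:interior}, applied to $A\cap K$, and by \eqref{eq:restrict},
\begin{equation}\label{eq:beta}
\beta\le C_1\Delta(A).
\end{equation}

Let $K'$ be a convex polytope close to $K$, and define $\eta',\beta'$ accordingly.
Apply Lemma~\ref{lemma:exterior} to $K'$ with $\eps=1/(20L)$. Then
\begin{align*}
\Gamma(A)-J(A,K')&\ge(L+1)\mu\big(A\cap(K_1\setminus K')\big)-L\mu(K_1\setminus K')\\
&\ge\eps\big(1-(9L+1)\eps\big)\eta'-(L+1)\big(3\Delta(A)+\beta'\big)-L\tau.
\end{align*}
Let $\tau\to0$ and $K'\to K$. The left-hand side tends to $0$, and $(9L+1)\eps\le\frac12$. Hence
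\[\eta\le40L(L+1)\big(3\Delta(A)+\beta\big).\]
Together with \eqref{eq:beta}, this bounds $\mu(A)-\Gamma(A)=\eta+L\beta$ by $C_2\Delta(A)$.
\end{proof}

The crude approximation is found by starting in a small box and repeatedly doubling the portion of $A$
under consideration. Lemma~\ref{lemma:improve} prevents any loss from accumulating.

\begin{lemma}\label{lemma:crude}
If $A\subset\reals^d$ is compact and $4C_2\Delta(A)<\mu(A)$, then $\Gamma(A)\ge\frac12\mu(A)$.
\end{lemma}

\begin{proof}
Let $\scriptq_0$ consist of one closed coordinate box containing $A$.
Form $\scriptq_{k+1}$ by cutting each box of $\scriptq_k$ into two closed boxes which contain equal
$\mu$-measures of $A$. Use hyperplanes perpendicular to a coordinate axis which depends only on $k$,
taking the axes in cyclic order.
Each step halves the average side length in one direction, and leaves the other averages unchanged.
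So the average diameter of the boxes of $\scriptq_k$ tends to $0$.

Call a box $Q$ deficient if
\[2C_2\,\mu\big((M(A)\setminus A)\cap Q\big)>\mu(A\cap Q).\]
The maximal deficient boxes have disjoint interiors.
The part of $A$ which they contain therefore has measure at most $2C_2\Delta(A)<\frac12\mu(A)$.
So for every $k$, at least half of the boxes of $\scriptq_k$ are contained in no deficient box.

Since $A$ is compact, there is $r>0$ with $\mu((A+B_r)\setminus A)\le\mu(A)/(8L)$.
For large $k$, at least a quarter of the boxes of $\scriptq_k$ have diameter less than $r$
and are contained in no deficient box.
These boxes lie in $A+B_r$, and together they contain at least a quarter of the measure of $A$.
So one of them, $Q$, satisfies $L\mu(Q\setminus A)\le\frac12\mu(A\cap Q)$. Taking $K=Q$ shows that
\begin{equation}\label{eq:half}
\Gamma(A\cap Q)\ge\tfrac12\mu(A\cap Q).
\end{equation}

Let $Q'$ be the parent of $Q$. Then $\Gamma(A\cap Q')\ge\Gamma(A\cap Q)\ge\frac14\mu(A\cap Q')$.
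Since $Q'$ is not deficient, Lemma~\ref{lemma:improve} and \eqref{eq:restrict} show that \eqref{eq:half}
holds for $Q'$ as well. Repeating this argument $k$ times proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:gauss}]
Let $A\subset\reals^d$ be compact. If $\mu(A)\le4C_2\Delta(A)$, take $K=\emptyset$.
Otherwise apply Lemmas~\ref{lemma:crude} and \ref{lemma:improve}, and \eqref{eq:gap}. In both cases
\begin{equation}\label{eq:inf}
\inf_K\mu(A\sd K)\le4C_2\Delta(A),
\end{equation}
where $K$ ranges over closed convex sets.

If $A\subset\reals^{\mathbb N}$ is compact, let $A_d$ be the cylinder over its projection onto the first
$d$ coordinates. Then $A_d$ decreases to $A$. The set $M(A_d)$ is the corresponding cylinder for the
compact set $M(A)$, so it decreases to $M(A)$.
Thus \eqref{eq:inf} also holds for compact sets with $\mu$ replaced by Gaussian measure on $\reals^{\mathbb N}$.

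If $A$ is a Borel set of finite measure and $A'\subset A$ is compact,
then $\Delta(A')\le\Delta(A)+\mu(A\setminus A')$. By inner regularity, \eqref{eq:inf} holds for $A$.
When $\Delta(A)>0$, this proves both theorems with $C=5C_2$.
When $\Delta(A)=0$, choose closed convex sets $K_j$ with $\mu(A\sd K_j)\le2^{-j}$,
and take the convex set $K=\bigcup_n\bigcap_{j\ge n}K_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PL}]
We may assume that $\int f>0$. Let $\tau>0$.
By Lusin's theorem there is a compact set $X$, on which $f$ is continuous and positive,
such that $\int_{\reals^d\setminus X}f\le\tau$. Let
\[A=\set{(x,v)\in X\times\reals^m:v\in[0,f(x)^{1/m}]^m}.\]
Each nonempty fiber of $M(A)$, over a point $z\in\reals^d$, is a cube of volume
\[\max\set{\Big(\frac{f(x)^{1/m}+f(x')^{1/m}}2\Big)^m:\ x,x'\in X,\ x+x'=2z}.\]
Since $f$ is bounded above and away from zero on $X$, this is at most $(1+\tau)h(z)$ for all $z$ once $m$ is large.
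Let $K\subset\reals^{d+m}$ be given by Theorem~\ref{thm:main}, and let $g(x)$ be the volume of its fiber over $x$.
Then $g$ is log-concave, and
\[\|f-g\|_1\le\tau+|A\sd K|\le\tau+C\Big((1+\tau)\int h-\int f+\tau\Big).\]
The constant $C$ does not depend on $m$, so we may let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pairs}]
Let $S=\frac12(A+B)$. Since $M(A\cap B)\subset S$, the deficit of $A\cap B$ is at most $\delta+\frac12|A\sd B|$.
Theorem~\ref{thm:main} and the triangle inequality give \eqref{eq:pair1}.

For $x,x'\in\reals^d$,
\[\tfrac12\Big(\big(A\cap(x-B)\big)+\big(B\cap(x'-A)\big)\Big)\subset S\cap\big(\tfrac{x+x'}2-S\big).\]
By \eqref{eq:BM}, the functions $f=\one_A*\one_B$ and $h=\one_S*\one_S$ satisfy the hypothesis of
Corollary~\ref{cor:PL}. Since $\int(h-f)=2\delta+\delta^2$, \eqref{eq:pair2} follows.
\end{proof}

\end{document}
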